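\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\title[A categorification of integral cell modules]{A categorification of integral cell modules\\ by symmetric algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}{Example}
\newtheorem{Remark}[prop]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\bH}{\mathbf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
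\newcommand{\rad}{\operatorname{rad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\baselineskip 14pt

\begin{abstract}
We categorify the cell modules of the Hecke algebra of any Coxeter group, in any
characteristic, by projective modules over graded symmetric algebras. For finite
groups we show that the half twist permutes the indecomposable projectives up to a
common shift, which gives a formula conjectured by Elias and Jensen. We deduce that
the full twist is not categorically diagonalizable in types $H_3$, $H_4$, $E_7$ and
$E_8$, contrary to a conjecture of Elias and Hogancamp.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns categorifications of the cell modules of a Hecke algebra, for an
arbitrary Coxeter group $W$ and over a field of arbitrary characteristic. The model is
the theorem of Khovanov, Mazorchuk and Stroppel (\cite{KMS}) for $W=S_n$ and the field
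$\C$. It says that the projective-injective modules in the principal block of a
parabolic category $\mathcal O$ categorify an integral Specht module, together with its
Kazhdan-Lusztig basis and its invariant form. The endomorphism algebra of the sum of
these modules is symmetric (\cite{MS1}).

The construction was extended to all Kazhdan-Lusztig cells of Weyl groups in \cite{MS2},
and then to the cell $2$-representations of \cite{MM}. For finite Coxeter groups in
characteristic zero, Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang proved that the
resulting algebras are weakly symmetric, and left open whether they are symmetric
(\cite[Section~1]{MMMTZ}). Parts of the theory have been carried over to infinite groups
in \cite{MMV} and \cite[Appendix~A]{CEO}. In characteristic $p$ one has to work with the
$p$-canonical basis and its cells (\cite{JW}, \cite{Je}). Two of the main tools, the
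positivity of the grading and Lusztig's $\ba$-function, are then not available.

We prove that every right cell module is categorified by the projective modules over a
graded {\it symmetric} algebra $A_\cR$, and we compute the graded Cartan matrix of this
algebra (Theorem~\ref{main}). There is no restriction on $W$, on the cell or on the
characteristic. In particular, the question from \cite{MMMTZ} has a positive answer. As
in \cite{KMS}, the bifunctor $\Hom$ gives a symmetric invariant form on the cell module.
It is non-degenerate for all finite $W$ in any characteristic, and for all $W$ in the
case of the Kazhdan-Lusztig basis (Proposition~\ref{form}).

For finite $W$ we also categorify the action of the longest element. Its Rouquier
complex, the {\it half twist}, permutes the indecomposable projective $A_\cR$-modules by
an involution, up to a shift which depends only on the two-sided cell
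(Theorem~\ref{half}). On Grothendieck groups this is the $p$-canonical analogue of a
formula of Mathas (\cite{Mat}). That analogue was conjectured by Elias and Jensen and
checked by computer up to rank $6$ (\cite[Conjecture~1.5]{EJ}). They also predict that
the homological shift is strictly monotone in the cell. We prove this last assertion for
the Kazhdan-Lusztig basis, but not in positive characteristic.

The square of the half twist, the {\it full twist}, therefore acts on projective
$A_\cR$-modules by a shift. Elias and Hogancamp conjectured that, in characteristic zero,
it is {\it categorically diagonalizable} for every finite Coxeter group, and proved this
for $S_n$ (\cite[Conjecture~1.18]{EH2}). Using the algebras $A_\cR$ we show that the
conjecture fails in types $H_3$, $H_4$, $E_7$ and $E_8$ (Theorem~\ref{full}).

After two preparatory sections we prove the categorification theorem, then treat the
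bilinear form, and finish with the two twists. All actions are written on the right.

\section{Coxeter groups, cell modules and the Hecke category}

Let $(W,S)$ be a Coxeter system of finite rank. Denote by $\bH$ its Hecke algebra over
$\Z[v,v^{-1}]$, with standard basis $H_w$ and quadratic relation
$H_s^2=1+(v^{-1}-v)H_s$. Let $\Bbbk$ be a field and let $\cH$ be the Hecke category of a
balanced, Demazure surjective realization of $W$ over $\Bbbk$ (see \cite{EW2}, and
\cite{Ha} for the condition under which it is defined). We write the tensor product as
juxtaposition, the unit as $\one$ and the grading shift as $(1)$. We put
$\Hom^\bullet(X,Y)=\bigoplus_n\Hom(X,Y(n))$ and suppress the coherence isomorphisms. The
general results below use only the following standard properties, see \cite{EW2} and
\cite{ARV}.

\begin{itemize}
\item[(H1)] The category $\cH$ is Krull-Schmidt, its morphism spaces are
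finite-dimensional, and $\End(\one)=\Bbbk$. The indecomposable objects are the pairwise
non-isomorphic $B_w(n)$, where $w\in W$ and $n\in\Z$. Each $B_w$ is a summand of a
product of objects $B_s$, $s\in S$, and $\End(B_w)$ has residue field $\Bbbk$. The split
Grothendieck ring of $\cH$ is $\bH$, with $[X(1)]=v[X]$ and $[B_s]=H_s+v$.
\item[(H2)] Rotation of diagrams is a contravariant involution $X\mapsto X^*$ with
$(XY)^*=Y^*X^*$ and $B_w(n)^*\cong B_{w^{-1}}(-n)$. The object $X^*$ is both a left and
a right dual of $X$, and both transposes of a morphism $f$ are equal to $f^*$.
\item[(H3)] Turning diagrams upside down is a contravariant monoidal involution $D$
which commutes with $*$ and satisfies $D(B_w(n))\cong B_w(-n)$.
\item[(H4)] The Rouquier complexes $F_s=(B_s\to\one(1))$, with $B_s$ in degree $0$, are
invertible in $K^b(\cH)$, with inverses $DF_s$, and satisfy the braid relations.
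\end{itemize}

The elements $b_w=[B_w]$ form a basis of $\bH$. For a Cartan realization in
characteristic $p$ it is the $p$-canonical basis. By the {\it Kazhdan-Lusztig case} we
mean that $\cH$ is the complexification of the category of Soergel bimodules from
\cite{EW1}, where for finite $W$ we use the geometric representation. Then $\{b_w\}$ is
the Kazhdan-Lusztig basis, the space $\Hom^\bullet(B_x,B_y)$ lives in non-negative
degrees, and its degree zero part has dimension $\delta_{x,y}$.

Write $b_xb_y=\sum_z\mu_{x,y}^zb_z$. By (H1)--(H3), the Laurent polynomial $\mu_{x,y}^z$
has non-negative coefficients, is invariant under $v\mapsto v^{-1}$, and equals
$\mu_{y^{-1},x^{-1}}^{z^{-1}}$. We say that $B_y$ {\it occurs} in $X$ if some $B_y(n)$
is a summand of $X$. Put $y\le_Rx$ if $B_y$ occurs in some $B_xZ$, and $y\le_{LR}x$ if it
occurs in some $Z'B_xZ$. The equivalence classes of these preorders are the {\it right}
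and the {\it two-sided cells}.

For a right cell $\cR$, the {\it cell module} $V_\cR$ is the span of the $b_y$ with
$y\le_R\cR$, modulo the span of those for which $y\notin\cR$. It is free over
$\Z[v,v^{-1}]$ with basis $\{b_w\}_{w\in\cR}$. Let $\cH_\cR\subset\cH$ consist of the
direct sums of shifts of the $B_y$ with $y\le_R\cR$. This subcategory is stable under
right multiplication by $\cH$.

\section{Modules over the Hecke category}

By an {\it $\cH$-module} we mean a contravariant linear functor $N$ from $\cH$, with the
morphism spaces $\Hom^\bullet$, to graded vector spaces with finite-dimensional
components, which preserves the degrees of morphisms. These functors form an abelian
category. For a finite-dimensional graded space $M$ put $h(M)=\sum_j\dim(M^j)v^j$.

The module $\widehat X=\Hom^\bullet(-,X)$ is projective. Each $\widehat{B_w}$ has a
largest proper submodule, and the simple quotient $L_w$ is given by
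$L_w(X)=\Hom^\bullet(X,B_w)/\rad$. Thus $h(L_w(X))$ is the coefficient of $b_w$ in
$[X]$. Every simple module is a shift of some $L_w$.

The category $\cH$ acts on modules by the exact functors
\begin{equation}\label{action}
(NY)(X)=N(XY^*).
\end{equation}
We have $\widehat XY\cong\widehat{XY}$, and the functors given by $Y$ and $Y^*$ are
biadjoint. Let $N^\circledast(X)$ be the graded dual of $N(DX)$. Then $\circledast$ is an
exact contravariant involution, and (H3) gives $L_w^\circledast\cong L_w$ and
$(NY)^\circledast\cong N^\circledast(DY)$. In particular, $L_xB_y$ is self-dual. It is
also a quotient of $\widehat{B_xB_y}$, so each of its non-zero quotients has a simple
quotient. Dualizing, we get
\begin{equation}\label{socle}
\begin{gathered}
\text{every non-zero submodule of $L_xB_y$ contains a shift of some $L_z$}\\
\text{such that $B_z$ occurs in $B_xB_y$.}
\end{gathered}
\end{equation}

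The next lemma adapts the construction of Duflo involutions from
\cite[Proposition~17]{MM}; see also \cite[Appendix~A]{CEO}. Its proof uses neither
finiteness of $W$ nor positivity of the grading.

\begin{lemma}\label{duflo}
Let $\cR$ be a right cell and $x\in\cR$. There exist $d\in\cR$, $a\in\Z$, a quotient $Q$
of $\widehat\one$ and a submodule $L\cong L_d(-a)$ of $Q$ with the following properties.
\begin{itemize}
\item[(i)] $LY=QY$ for all $Y\in\cH_\cR$.
\item[(ii)] Let $y\le_R\cR$. If $y\notin\cR$, then $QB_y=0$. If $y\in\cR$, then $QB_y$
has simple top $L_y$ and simple socle $L_y(-2a)$.
\item[(iii)] $d=d^{-1}$.
\item[(iv)] If $f$ is a morphism in $\cH_\cR$ and $Qf\ne0$, then $\id_{B_x}$ factors
through $fZ$ for some $Z\in\cH$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\varepsilon:\widehat\one\to L_xB_x^*$ by sending
$\varphi\in\Hom^\bullet(X,\one)$ to the class of $\varphi B_x$ in $L_x(XB_x)$, and let
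$Q\ne0$ be its image. By \eqref{socle}, $Q$ has a submodule $L\cong L_d(-a)$ such that
$B_d$ occurs in $B_xB_x^*$. So $d\le_Rx$. Since $L_x(B_dB_x)=(L_xB_x^*)(B_d)\neq0$, we
also have $x\le_Rd$. Hence $d\in\cR$.

Let $\pi:QB_x\to L_x$ be adjoint to the inclusion $Q\subset L_xB_x^*$. Its restriction to
$LB_x$ is adjoint to the inclusion of $L$, and so is non-zero. As $QB_x$ is a quotient of
$\widehat{B_x}$, all its proper submodules lie in $\ker\pi$. Therefore $LB_x=QB_x$, that
is, $(Q/L)B_x=0$. Then $Q/L$ is annihilated by all summands of all $B_xZ$, which
proves (i).

For $y\le_R\cR$ the module $QB_y=LB_y$ is a quotient of $\widehat{B_y}$. If it is
non-zero, then it has top $L_y$. In that case $L(B_yB_y^*)\ne0$, so $d\le_Ry$ and
$y\in\cR$. Conversely, if $y\in\cR$, then $B_x$ occurs in some $B_yZ$, and $QB_x\ne0$
implies $QB_y\ne0$. The self-dual module $L_dB_y\cong QB_y(a)$ then has top $L_y(a)$ and
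hence socle $L_y(-a)$. This proves (ii).

Since $(B_xB_x^*)^*=B_xB_x^*$, the object $B_{d^{-1}}$ also occurs in $B_xB_x^*$. Thus
(ii) applies to $y=d^{-1}$. The surjection $L_dB_d\to L_d(a)$ is adjoint to a non-zero
map $L_d(-a)\to L_dB_{d^{-1}}$. By (ii), the socle of the target is a shift of
$L_{d^{-1}}$, and (iii) follows.

Finally, let $f:X\to Y$, and let $\varphi:XY^*\to\one$ be the composition of $fY^*$ with
the evaluation. If $Qf\ne0$, then $f$ has non-zero image in $(QY)(X)=Q(XY^*)$. This image
is $\varepsilon(\varphi)$. So $\varphi B_x$ is not in the radical, which means that it is
a split epimorphism onto $B_x$. We get (iv) with $Z=Y^*B_x$.
\end{proof}

\section{A categorification of the cell modules}

Fix a right cell $\cR$ and keep the notation of Lemma~\ref{duflo}. Let $\cP_\cR$ be the
full subcategory of $\cH$-modules with objects $QY$, $Y\in\cH_\cR$. Set
$$A_\cR=\bigoplus_{x,y\in\cR}\Hom^\bullet(QB_x,QB_y),$$
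and let $e_w$ be the identity of $QB_w$. Denote by $\cC_\cR$ the abelian category of
graded $A_\cR$-modules $N=\bigoplus_wNe_w$ such that every $Ne_w$ is finite-dimensional.
Such modules are contravariant functors on $\cP_\cR$, so $\cH$ acts on $\cC_\cR$ by
formula \eqref{action}. Put $P_w=e_wA_\cR$, and let $K_0^P(\cC_\cR)$ be the split
Grothendieck group of finitely generated graded projective $A_\cR$-modules.

\begin{theorem}\label{main}
Let $W$, $\Bbbk$ and $\cR$ be arbitrary.
\begin{itemize}
\item[(a)] For $x,y\in\cR$ we have $h(\Hom^\bullet(P_x,P_y))=v^a\mu_{x,y^{-1}}^d$. In
particular, $P_y\in\cC_\cR$.
\item[(b)] The category $\cH$ acts on $\cC_\cR$ by exact functors which preserve finitely
generated projective modules, and $[P_w]\mapsto b_w$ is an isomorphism of $\bH$-modules
$K_0^P(\cC_\cR)\cong V_\cR$.
\item[(c)] The algebra $A_\cR$ is symmetric. More precisely, there is a linear form
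$t:A_\cR\to\Bbbk$, vanishing outside degree $2a$, such that $t(fg)=t(gf)$ and
$(f,g)\mapsto t(fg)$ is a perfect pairing between $e_yA_\cR e_x$ and $e_xA_\cR e_y$ for
all $x,y\in\cR$.
\end{itemize}
\end{theorem}

Forgetting the grading amounts to setting $v=1$, and gives a categorification of the
corresponding $\Z[W]$-module.

\begin{proof}
Let $X,Y\in\cH_\cR$ and consider the maps
$$\Hom^\bullet(X,Y)\longrightarrow\Hom^\bullet(QX,QY)\longrightarrow
\Hom^\bullet(\widehat X,QY)=(QY)(X).$$
The second one is injective, since $QX$ is a quotient of $\widehat X$. The composition is
surjective, since $QY$ is a quotient of $\widehat Y$. Hence the functor $Y\mapsto QY$ is
full, and Lemma~\ref{duflo}(i) gives
\begin{equation}\label{hom}
\Hom^\bullet(QX,QY)\cong(LY)(X)=L(XY^*).
\end{equation}
Under this isomorphism, precomposition with $Qg$ becomes $L(gY^*)$ and postcomposition
with $Qg$ becomes $L(Xg^*)$. Taking $X=B_x$ and $Y=B_y$ we obtain (a).

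The Yoneda embedding identifies $\cP_\cR$ with the category of finitely generated
projective $A_\cR$-modules, and $QB_w$ with $P_w$. By adjunction it commutes with the
action of $\cH$. By Lemma~\ref{duflo}(ii) the objects $QB_w(n)$, $w\in\cR$, are
indecomposable and pairwise non-isomorphic, while the remaining indecomposable objects of
$\cH_\cR$ go to zero. Since $(QY)Z=Q(YZ)$, this proves (b).

For (c), use Lemma~\ref{duflo}(iii) to fix an isomorphism $j:B_d\to B_d^*$. For
$Z\in\cH$ define
$$L_d(Z)\times L_d(Z^*)\to\End^\bullet(B_d)/\rad=\Bbbk,\qquad
\{p,q\}=p\circ q^*\circ j.$$
This pairing has degree zero. It is perfect, as one sees by decomposing $Z$ into
indecomposable summands. For $u:Z'\to Z$, $p\in L_d(Z)$ and $q\in L_d(Z'^*)$, the
equality $u^{**}=u$ gives
\begin{equation}\label{nat}
\{p\circ u,q\}=\{p,q\circ u^*\}.
\end{equation}
Take $Z=XY^*$, so that $Z^*=YX^*$. By \eqref{hom} we obtain perfect pairings
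$$\{-,-\}:\Hom^\bullet(QX,QY)\times\Hom^\bullet(QY,QX)\to\Bbbk,$$
which vanish unless the degrees add up to $2a$. Apply \eqref{nat} first to $u=gY^*$,
where $u^*=Yg^*$, and then to $u=Xg^*$, where $u^*=gX^*$. As $Y\mapsto QY$ is full, we
get
$$\{f\circ g,f'\}=\{f,g\circ f'\}\qquad\text{and}\qquad
\{g\circ f,f'\}=\{f,f'\circ g\}$$
for all morphisms in $\cP_\cR$ for which these expressions make sense. Put
$t(f)=\{f,e_w\}$ for $f\in e_wA_\cR e_w$, and $t=0$ on $e_yA_\cR e_x$ for $x\ne y$. For
$f\in e_yA_\cR e_x$ and $g\in e_xA_\cR e_y$ the two identities give
$t(fg)=\{f,g\}=t(gf)$, as required.
\end{proof}

\begin{Remark}
By Lemma~\ref{duflo}(iv), $\cP_\cR$ is the quotient of $\cH_\cR$ by its largest proper
$\cH$-stable ideal. So it does not depend on our choices, and for finite $W$ it is the
cell $2$-representation of $\cR$. In the Kazhdan-Lusztig case for a Weyl group, $\cC_\cR$
is therefore the category from \cite{MS2}, which includes the categories of \cite{KMS}
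(see \cite[Section~7]{MM}). The algebra considered in \cite{MMMTZ} is $eA_\cR e$, where
$e$ is the sum of the $e_w$ over $w\in\cR\cap\cR^{-1}$. It is symmetric by
Theorem~\ref{main}(c).
\end{Remark}

\begin{Example}
{\bf Specht modules.}
Let $W=S_n$, with its permutation realization over any field. For a partition $\lambda$,
let $\cR$ contain the longest element of the Young subgroup $S_\lambda$. The $b_y$ with
$y\le_R\cR$ span the permutation module
$$M=\{m\in\bH\mid b_sm=(v+v^{-1})m\text{ for all }s\in S\cap S_\lambda\},$$
see \cite{JW} and \cite{Je}. By \cite[Theorem~4.33]{Je}, the cells are given by the
Robinson-Schensted correspondence. There are as many two-sided cells as irreducible
modules, so over $\Q(v)$ each two-sided cell gives a single matrix algebra, and $V_\cR$
becomes irreducible by a dimension count. Its shape dominates $\lambda$ by Young's rule.
Different $\lambda$ give different shapes, so the shape is $\lambda$. This irreducible
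module has multiplicity one in $M$, and $V_\cR$ is torsion-free. Hence the kernel of
$M\to V_\cR$ does not depend on $\Bbbk$. Thus, over every field, $\cC_\cR$ categorifies
the integral Specht module of \cite{KMS}, now with its $p$-canonical basis. In this type
one can also use cyclotomic Hecke algebras, see \cite{BK}.
\end{Example}

\begin{Example}\label{c2}
{\bf Type $C_2$ in characteristic $2$.}
With the labeling of \cite{EJ} we have $b_{sts}=b_sb_tb_s$, and $\{s\}$ and $\{st,sts\}$
are right cells. The first gives the dual numbers. They categorify the character
$s\mapsto1$, $t\mapsto-1$, which is not a Kazhdan-Lusztig cell module. For the second,
$d=sts$ and $a=1$. From $b_sb_tb_sb_t=2b_{st}+b_{stst}$ we get the graded Cartan matrix
$$\begin{pmatrix}1+v^2&2v\\2v&2+2v^2\end{pmatrix}.$$
So the degree zero part of $A_\cR$ need not be semisimple.
\end{Example}

\section{The bilinear forms}

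The functor $\mathbf D(U)=U^\circledast(-2a)$ is a duality on $\cP_\cR$, and
$\mathbf D(QY)\cong Q(DY)$. Following \cite{KMS}, for $P,P'\in\cP_\cR$ we put
$\beta(P,P')=h(\Hom^\bullet(P,\mathbf DP'))$. A bilinear form on an $\bH$-module is
called {\it invariant} if all $H_s$ are self-adjoint with respect to it.

\begin{prop}\label{form}
The function $\beta$ induces a symmetric invariant $\Z[v,v^{-1}]$-bilinear form on
$V_\cR$, with Gram matrix $(v^a\mu_{x,y^{-1}}^d)_{x,y\in\cR}$. This form is
non-degenerate in the Kazhdan-Lusztig case. If $W$ is finite, then it is non-degenerate
for every $\Bbbk$, and remains so at $v=1$.
\end{prop}

For finite $W$ it follows that $K_0^P(\cC_\cR)$ embeds into the Grothendieck group
$K_0(\cC_\cR)$. We do not know whether the form is non-degenerate for infinite $W$ in
positive characteristic.

Example~\ref{c2} shows that the grading argument from \cite{KMS} does not work in
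general. We replace it by the following lemma. Part (i) is due to \cite{KMMZ} over
algebraically closed fields, and part (ii) to \cite{KM}. We include a version of their
Perron-Frobenius argument which gives both parts at once.

\begin{lemma}\label{proj}
Let $W$ be finite and let $\cJ$ be the two-sided cell containing $\cR$.
\begin{itemize}
\item[(i)] The module $NB_z$ is projective for all $N\in\cC_\cR$ and $z\in\cJ$.
\item[(ii)] If $y,z\in\cJ$ and $y\le_Rz$, then $y$ and $z$ lie in the same right cell.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B=\bigoplus_{w\in W}B_w$ and let $m_{zy}$ be the total multiplicity of the shifts of
$B_y$ in $B_zB$. It is positive exactly when $y\le_Rz$. For a right cell $\cR'$, let
$\theta(\cR')$ be the Perron-Frobenius eigenvalue of the positive matrix
$(m_{zy})_{z,y\in\cR'}$. A positive right eigenvector for $\cR$ defines an additive,
shift-invariant function $\rho$ on $\cP_\cR$ which is positive on non-zero objects and
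satisfies $\rho(PB)=\theta(\cR)\rho(P)$. For $N\in\cC_\cR$, define $\rho(N)$ to be the
value of $\rho$ on the projective cover of $N$.

Let $f:P'\to P$ be a minimal projective presentation of $N$. The surjection $PB\to NB$
shows that $\rho(NB)\le\theta(\cR)\rho(N)$. If equality holds, then this surjection is a
projective cover. In that case $fB$, and hence every $fZ$, lies in the radical. So $f=0$
by Lemma~\ref{duflo}(iv), and $N$ is projective.

Now let $\cR'\subset\cJ$ be a right cell and put $r_y=\rho(NB_y)$. For $z\in\cR'$ we have
\begin{equation}\label{pf}
\sum_{y\in\cR'}m_{zy}r_y\;\le\;\sum_{y\in W}m_{zy}r_y=\rho(NB_zB)\;\le\;\theta(\cR)r_z.
\end{equation}
If $N=A_\cR$, then $r_y>0$ for all $y\in\cJ$. Indeed, $B_d$ occurs in some $Z'B_yZ$, and
it does not annihilate $\cP_\cR$ because $\mu_{d,d}^d\ne0$. Pairing \eqref{pf} with a
positive left eigenvector for $\cR'$, we get $\theta(\cR')\le\theta(\cR)$. By symmetry,
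$\theta(\cR')=\theta(\cR)$. The same pairing now shows that both inequalities in
\eqref{pf} are equalities, for every $N$. The second equality gives (i). The first one,
for $N=A_\cR$, gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{form}]
The function $\beta$ is additive, and shifting either argument by $(1)$ multiplies it by
$v$. The Gram matrix is given by Theorem~\ref{main}(a), and it is symmetric because
$d=d^{-1}$. The form is invariant since $B_s$ acts by a self-adjoint functor which
commutes with $\mathbf D$. In the Kazhdan-Lusztig case the Gram matrix is congruent to
the identity modulo $v\Z[v]$, so all its finite principal minors are non-zero.

Let $W$ be finite. Set $v=1$ and extend scalars to $\Q$. The Gram matrix becomes the
Cartan matrix of $A_\cR$, so an element $u$ of its kernel maps to zero in $K_0(\cC_\cR)$.
Let $z\in\cJ$. Short exact sequences of projective modules split, so by
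Lemma~\ref{proj}(i) the rule $[N]\mapsto[NB_z]$ defines a map
$K_0(\cC_\cR)\to K_0^P(\cC_\cR)$. Hence $ub_z=0$. The same holds for $z<_{LR}\cJ$, since
such $b_z$ annihilate $V_\cR$. Thus $u$ is annihilated by the two-sided ideal
$I\subset\Q[W]$ spanned by all $b_z$ with $z\le_{LR}\cJ$. As $\Q[W]$ is semisimple, $I$
has a unit element. It acts as the identity on $V_\cR$, which is a subquotient of $I$.
Therefore $u=0$.
\end{proof}

\section{The half twist}

From now on $W$ is finite, with longest element $w_0$. Let $T\in K^b(\cH)$ be the product
of the $F_s$ along a reduced expression of $w_0$. Its class is $H_{w_0}$, and
$DT\cong T^{-1}$. Recall that a bounded complex over a Krull-Schmidt category is homotopy
equivalent to a {\it minimal} one, whose differentials lie in the radical. The minimal
complex is a direct summand of the original one and is unique up to isomorphism.

\begin{theorem}\label{half}
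Let $\Bbbk$ be arbitrary and let $\cJ$ be a two-sided cell. There are integers
$\bc=\bc(\cJ)\ge0$ and $\bx=\bx(\cJ)$, and an involution $w\mapsto w^\sharp$ of $\cJ$
preserving each right cell, with the following property. For $w\in\cJ$, the minimal
complex of $B_wT$ has one summand $B_{w^\sharp}(\bx)$ in degree $\bc$, and all other
indecomposable summands of its terms belong to two-sided cells strictly below $\cJ$. In
particular,
$$P_wT\cong P_{w^\sharp}(\bx)[-\bc]\qquad\text{and}\qquad
b_wH_{w_0}\equiv(-1)^{\bc}v^{\bx}\,b_{w^\sharp}\quad\text{modulo lower cells}.$$
\end{theorem}

\begin{theorem}\label{sharp}
In the Kazhdan-Lusztig case $\bc(\cJ)=\ba(w_0\cJ)$, where $\ba$ is Lusztig's function. In
particular, $\bc$ is strictly increasing with respect to $\le_{LR}$. Moreover, the
summands from lower cells in Theorem~\ref{half} lie in degrees less than $\bc(\cJ)$.
\end{theorem}

For $S_n$ in characteristic zero both theorems are proved in \cite{EH2}, where they are
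conjectured for all finite Coxeter groups. Type $C_2$ in characteristic $2$ is treated in
\cite{EJ}. Closely related statements are known for Weyl groups in characteristic zero
(\cite{Maz}, \cite{BFO}) and for categorical actions of simply laced Lie algebras
(\cite{HLLY}). Our use of Lemma~\ref{proj} is modeled on the theory of exact module
categories from \cite{EO}.

We first recall why conjugation by $T$ preserves $\cH$; see \cite{EH3} for finer results.
Put $G_s=F_s(-1)[1]$. There is a distinguished triangle
\begin{equation}\label{tri}
B_s(-1)\longrightarrow\one\overset{\iota_s}{\longrightarrow}G_s\longrightarrow
B_s(-1)[1],
\end{equation}
and $\iota_s$ is a basis of $\Hom(\one,G_s)$. The monoidal triangulated autoequivalence
$\sigma(X)=T^{-1}XT$ sends $G_s$ to $G_{s'}$, where $s'=w_0sw_0$, by the braid relations.
So it sends $\iota_s$ to a non-zero multiple of $\iota_{s'}$, and
$\sigma(B_s)\cong B_{s'}$. By (H1), every $\sigma(B_w)$ is then isomorphic to some
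$B_{w'}(n)$. Since $v^nb_{w'}=H_{w_0}^{-1}b_wH_{w_0}$, the elements $w$ and $w'$ lie in
the same two-sided cell.

\begin{proof}[Proof of Theorem~\ref{half}]
Let $\cR$ be the right cell of $w$. In $K^b(\cP_\cR)$ we have
$P_dB_wT\cong(P_dT)\sigma(B_w)$. The action is exact, so the cohomology modules of this
complex are $H^i(P_dT)\sigma(B_w)$. They are projective by Lemma~\ref{proj}(i). Hence
$P_dB_wT$ is a direct sum of shifted projective modules.

The module $L_dB_w$ has top $L_w(a)$ and is a quotient of $\widehat{B_dB_w}$, so $B_w$
occurs in $B_dB_w$. Thus a grading shift of $P_wT$ is a summand of $P_dB_wT$. It is
indecomposable because $T$ is invertible. We conclude that
$$P_wT\cong P_{w^\sharp}(j_w)[-c_w]$$
for some $w^\sharp\in\cR$ and some integers $j_w$ and $c_w$. Here $c_w\ge0$, since $T$
lives in non-negative degrees. Invertibility of $T$ also shows that $\sharp$ is a
permutation of $\cR$.

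Let $C$ be the minimal complex of $B_wT$. Its terms lie in $\cH_\cR$. The functor
$Y\mapsto QY$ is full, so $QC$ is minimal as well. Hence $QC$ is isomorphic to
$P_{w^\sharp}(j_w)[-c_w]$ as a complex. This means that exactly one indecomposable
summand of the terms of $C$ belongs to $\cR$. The others are strictly below $\cR$, and so
strictly below $\cJ$ by Lemma~\ref{proj}(ii).

Next we show that $c_w$ and $j_w$ are constant on $\cJ$. Given $z\in\cJ$, choose products
$X$ and $Y$ of objects $B_s$ such that $B_z$ occurs in $XB_wY$. Write
$[XB_wY]=\sum_un_ub_u$. Pass to the quotient of $\cH$ by the morphisms which factor
through sums of objects from cells strictly below $\cJ$. In its homotopy category, the
isomorphism $XB_wYT\cong XB_wT\sigma(Y)$ reads
$$\bigoplus_{u\in\cJ}B_{u^\sharp}^{\oplus n_u}(j_u)[-c_u]\cong
XB_{w^\sharp}\sigma(Y)(j_w)[-c_w].$$
Both sides have zero differential and $n_z\ne0$, so $c_z=c_w$. Moreover,
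$v^{j_z-j_w}n_z$ is the coefficient of $b_{z^\sharp}$ in $[XB_{w^\sharp}\sigma(Y)]$. Both
this coefficient and $n_z$ are invariant under $v\mapsto v^{-1}$, because $X$, $Y$ and
$\sigma(Y)$ are products of objects $B_s$. Therefore $j_z=j_w$.

Finally, $H_{w_0}^2$ specializes to $1$ at $v=1$, which forces $w^{\sharp\sharp}=w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We use the following known facts.
\begin{itemize}
\item[(1)] $\bx(\cJ)=\ba(w_0\cJ)-\ba(\cJ)$ (\cite{Mat}, see \cite[Section~1.1]{EJ}).
\item[(2)] Multiplication by $w_0$ reverses $\le_{LR}$. The function $\ba$ is constant on
two-sided cells and strictly decreasing on their poset. No power of $v$ below
$v^{-\ba(z)}$ appears in $\mu_{x,y}^z$, and no power below $v^{\ba(z)}$ appears in the
coefficient $h_z$ of $H_e$ in $b_z$ (\cite[Chapters~11 and 13--15]{Lu}).
\item[(3)] The coefficient of $b_z$ in $H_{w_0}$ is $\pm h_{w_0z}$
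(\cite[Theorem~3.1]{KL}).
\item[(4)] The $i$-th term of the minimal complex of $T$ is a sum of objects of the form
$B_z(i)$ (\cite[Theorem~6.9]{EW1}).
\end{itemize}
By (2)--(4), $B_z$ can occur in the $i$-th term of this minimal complex only if
$i\ge\ba(w_0z)$. By Theorem~\ref{half}, $B_{w^\sharp}(\bx)$ is therefore a summand of
$B_wB_z(\bc)$ for some $z$ with $\bc\ge\ba(w_0z)$. As $w^\sharp\le_{LR}z$, we get
$\bc\ge\ba(w_0\cJ)$. On the other hand, $v^{\bx-\bc}$ appears in $\mu_{w,z}^{w^\sharp}$,
so $\bc\le\bx+\ba(\cJ)=\ba(w_0\cJ)$. Strict monotonicity now follows from (2).

We prove the last claim by induction on $\cJ$. Suppose that it fails for the minimal
complex $C$ of $B_wT$. Then the last non-zero term $C^n$, where $n\ge\bc(\cJ)$, has a
summand $B_y(j)$ with $y$ in a cell $\cJ'<_{LR}\cJ$. By minimality, the inclusion
$B_y(j)[-n]\to C$ is not null-homotopic. Hence there is a non-zero morphism
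$B_yT^{-1}(j)[-n]\to B_w$. But $B_yT^{-1}\cong D(B_yT)$, so by induction the source is
equivalent to a complex in degrees at least $n-\bc(\cJ')>0$. This is a contradiction.
\end{proof}

\section{The full twist}

In this section we are in the Kazhdan-Lusztig case. Put $\Phi=T^2$ and
$\Sigma_\cJ=\one(2\bx(\cJ))[-2\bc(\cJ)]$. Theorem~\ref{half} gives
\begin{equation}\label{scalar}
P_w\Phi\cong P_w\Sigma_\cJ\qquad\text{for all }w\in\cJ.
\end{equation}
It is natural to ask whether these isomorphisms are induced by a morphism
$\Sigma_\cJ\to\Phi$.

Following \cite{EH1} and \cite{EH2}, call a finite direct sum of objects $\one(m)[n]$ a
{\it scalar object}. A {\it diagonalization} of $\Phi$ includes finitely many morphisms
$\alpha_i$ from scalar objects to $\Phi$, and a presentation of $\one$ as an iterated
extension of complexes in $K^-(\cH)$, each annihilated by the cone of some $\alpha_i$. The
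related notion of {\it prediagonalizability} requires the product of the cones of the
$\alpha_i$ to be contractible.

\begin{theorem}\label{full}
Let $W$ be of type $H_3$, $H_4$, $E_7$ or $E_8$. There is a two-sided cell $\cJ$ with
$\bx(\cJ)\not\equiv\ell(w_0)\pmod 2$. Let $\cR$ be a right cell in such a $\cJ$, and let
$\alpha$ be any morphism from a scalar object to $\Phi$. Then the cone of $\alpha$
annihilates no non-zero object of $K^-(\cP_\cR)$. Consequently, $\Phi$ is neither
diagonalizable nor prediagonalizable.
\end{theorem}

By extension of scalars, the last assertion also holds for real Soergel bimodules. The
parity in the theorem is the one behind Springer's observation that some representations
of these Hecke algebras are not defined over a field of rational functions in $v^2$, see
\cite[Section~9.2]{GP}.

\begin{proof}
In these four types all simple reflections are conjugate, and $w_0$ acts as $-1$ in the
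geometric representation. The length of $w_0$ is $15$, $60$, $63$ and $120$ respectively.
If an irreducible character $\chi$ of $W$ belongs to $\cJ$, then $H_{w_0}^2$ acts on the
corresponding representation by $v^{2\bx(\cJ)}$, while $H_s$ has determinant
$\pm v^{-\chi(s)}$. Hence $\bx(\cJ)=-\ell(w_0)\chi(s)/\chi(1)$. The four groups have
irreducible characters with
$$(\chi(1),\chi(s))=(4,0),\quad(16,4),\quad(512,0),\quad(4096,512)$$
respectively (\cite{GP}). These give $\bx(\cJ)=0,-15,0,-15$, which proves the first
claim. The last claim follows from the second one by acting on some $P_w$.

It remains to prove the second claim. For any right cell $\cR$ in any two-sided cell
$\cJ$, put
$$E=\Hom(\Sigma_\cJ,\Phi),\qquad
E^0=\{\delta\in E\mid P_w\delta=0\text{ for all }w\in\cR\}.$$
We will compute the action of conjugation by $T$ on $E/E^0$ in two ways.

\smallskip
{\it Step 1. If $\alpha:\Sigma\to\Phi$ is a morphism from a scalar object and $C\alpha$
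is invertible for some non-zero $C\in K^-(\cP_\cR)$, then $E\ne E^0$.}

Consider the Poincar\'e series of the cohomology,
$$p(C)=\sum_{i,j}\dim\Hom(A_\cR,C(j)[i])\,u^iv^j.$$
It is a non-zero element of the integral domain $\Z[v,v^{-1}]((u^{-1}))$. Since $\Phi$ is
invertible, \eqref{scalar} gives $p(C\Phi)=p(C\Sigma_\cJ)$. So
$p(C\Sigma)=p(C\Sigma_\cJ)$, and cancelling $p(C)$ we get $\Sigma\cong\Sigma_\cJ$. Thus
$\alpha\in E$. Choose a non-zero morphism $f:P\to C$, where $P$ is a shift of some $P_w$.
Then $(f\Phi)\circ(P\alpha)=(C\alpha)\circ(f\Sigma)\ne0$, so $\alpha\notin E^0$.

\smallskip
{\it Step 2. If $\delta\in E\setminus E^0$, then $C\delta$ is invertible for all
$C\in K^b(\cP_\cR)$.}

We have $\End(P_w)=\C$, so by \eqref{scalar} each $P_w\delta$ is zero or invertible. If
$f:P_y\to P_w(j)$ is non-zero, then the equality
$(f\Phi)\circ(P_y\delta)=(P_w(j)\delta)\circ(f\Sigma_\cJ)$ shows that $P_y\delta$ is
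invertible if and only if $P_w\delta$ is. Such an $f$ exists whenever $y,w\in\cR$ and
$B_y$ occurs in $B_wB_s$. Indeed, in that case $ys<y$, so
$P_yB_s\cong P_y(1)\oplus P_y(-1)$, while
$$\Hom^\bullet(P_yB_s,P_w)\cong\Hom^\bullet(P_y,P_wB_s)\ne0.$$
Any two elements of $\cR$ are joined by a chain of such pairs. Hence all $P_w\delta$ are
invertible, and the claim follows by taking shifts and cones.

\smallskip
Since the homological shift in $\Sigma_\cJ$ is even, we may identify $\Sigma_\cJ X$ with
$X\Sigma_\cJ$, naturally in $X$ and without signs. Given an invertible $G\in K^b(\cH)$
and an isomorphism $\gamma:\Phi G\to G\Phi$, define a linear automorphism $\Ad_G$ of $E$
by
$$G\Ad_G(\delta)=\gamma\circ(\delta G).$$
For $G=G_s$ such an isomorphism $\gamma_s$ exists by the braid relations. The space
$\Hom(\Phi,G_s\Phi)$ is one-dimensional, so we can normalize $\gamma_s$ by
$\gamma_s\circ(\Phi\iota_s)=\iota_s\Phi$. From now on, $G$ is the product of the $G_s$
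along a reduced expression of $w_0$, which is a shift of $T$, and $\gamma$ is the
corresponding composition of the $\gamma_s$. Then $\Ad_G$ is a composition of maps
$\Ad_{G_s}$. None of these choices depends on $\cJ$.

\smallskip
{\it Step 3. If $\cR\ne\{w_0\}$, then $\Ad_G$ induces the identity on $E/E^0$.}

Fix $s\in S$. There is $w\in\cR$ with $ws>w$. Otherwise $s$, and with it all of $W$,
would act trivially on $V_\cR$ at $v=1$. Then $b_{w_0}$ would not annihilate $V_\cR$,
which forces $\cR=\{w_0\}$. For this $w$, the module $P_w$ is not a summand of
$P_wB_s(-1)$. So $P_w\iota_s\ne0$ by \eqref{tri}.

For $\delta\in E$, the interchange law gives
\begin{align*}
(G_s\Ad_{G_s}(\delta))\circ(\iota_s\Sigma_\cJ)
&=\gamma_s\circ(\delta G_s)\circ(\Sigma_\cJ\iota_s)
=\gamma_s\circ(\Phi\iota_s)\circ\delta\\
&=(\iota_s\Phi)\circ\delta=(G_s\delta)\circ(\iota_s\Sigma_\cJ).
\end{align*}
Thus $\delta'=\Ad_{G_s}(\delta)-\delta$ satisfies
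$(P_wG_s\delta')\circ(P_w\iota_s\Sigma_\cJ)=0$. Hence $(P_wG_s)\delta'$ is not
invertible, and $\delta'\in E^0$ by Step~2.

\smallskip
{\it Step 4. There is $\kappa\in\C^\times$, independent of $\cJ$, such that $\Ad_G$ is
multiplication by $(-1)^{\bx(\cJ)}\kappa$.}

We view $\cH$ as a category of graded bimodules over the polynomial ring $R$, whose
generators have degree $2$. For a bimodule $X$, let $X'$ be $X$ with both actions twisted
by $w_0$. Since $w_0=-1$, the map
$$\zeta_X:X'\to X,\qquad m\mapsto(\sqrt{-1})^{\deg m}\,m,$$
is a natural isomorphism of bimodules. It satisfies $\zeta_{X(2)}=-\zeta_X(2)$.

The only cohomology of $F_s^{\pm1}$ is the twisted bimodule $R_s(\mp1)$. This bimodule
and all terms of our complexes are free on either side. So for $X\in\cH$ the K\"unneth
formula gives $H^0(G^{-1}XG)\cong X'$, naturally in $X$ and compatibly with the grading
shift. We saw after \eqref{tri} that $G^{-1}XG$ is homotopy equivalent to a bimodule
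placed in degree $0$. Therefore the natural truncation maps
$$G^{-1}XG\longleftarrow\tau_{\le0}(G^{-1}XG)\longrightarrow X'$$
are homotopy equivalences of complexes of bimodules.

For a bounded complex $X$, apply this to each term and take total complexes. The
resulting maps are again homotopy equivalences, as their cones are finite iterated cones
of contractible complexes. The signs involved depend only on the parities of the
homological degrees. We get a natural isomorphism $G^{-1}XG\cong X'$ on $K^b(\cH)$ which
commutes with $(1)$ and $[2]$. Composing it with $\zeta$ and multiplying by $G$, we obtain
a natural isomorphism $\psi_X:XG\to GX$ with
$$\psi_{X(2)}=-\psi_X(2)\qquad\text{and}\qquad\psi_{X[2]}=\psi_X[2].$$
Invertible objects have only scalar endomorphisms. So $\psi_\one$ is a scalar $\kappa_1$,
and $\gamma=\kappa_2\psi_\Phi$ for a scalar $\kappa_2$. For $\delta\in E$, naturality of
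$\psi$ gives
$$\gamma\circ(\delta G)=\kappa_2\,(G\delta)\circ\psi_{\Sigma_\cJ}
=(-1)^{\bx(\cJ)}\kappa_1\kappa_2\,(G\delta).$$
This is the claim, with $\kappa=\kappa_1\kappa_2$.

\smallskip
To finish, first take $\cR=\cJ=\{e\}$, where $\bx=\bc=\ell(w_0)$. Written as a product of
the $F_s$, the complex $\Phi$ has last term $\Sigma_\cJ$, and all its other terms
annihilate $P_e$. So the inclusion of the last term lies in $E\setminus E^0$. Steps~3
and~4 give $\kappa=(-1)^{\ell(w_0)}$.

Now let $\bx(\cJ)\not\equiv\ell(w_0)\pmod2$. Then $\cJ\neq\{w_0\}$, since
$\bx(\{w_0\})=-\ell(w_0)$. The map $\Ad_G$ acts on $E/E^0$ as $1$ by Step~3 and as $-1$
by Step~4. Hence $E=E^0$, and Step~1 completes the proof.
\end{proof}

\end{document}
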